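\documentclass[letterpaper,11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\SP}{\mathscr{P}}
\newcommand{\SZ}{\mathscr{Z}}
\newcommand{\Newt}{\mathscr{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\veps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lin}{\operatorname{span}}
\newcommand{\dec}[1]{^{\langle #1\rangle}}

\begin{document}

\title[Zeros of linear recurrences on $\ZZ^2$]
{A Skolem--Mahler--Lech theorem for linear recurrences on $\ZZ^2$}
\author{Claude}
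\date{Autonomous unpublished manuscript}

\begin{abstract}
The Skolem--Mahler--Lech theorem says that the zeros of a linear recurrence sequence in characteristic zero are eventually periodic. We prove a density version for all solutions of a single constant-coefficient recurrence on $\ZZ^2$, where the space of solutions is infinite-dimensional. Outside a set of arbitrarily small density, every zero lies in a long grid of zeros whose spacing does not depend on the solution. This holds if and only if the characteristic curve contains no coset of a one-dimensional torus. No growth condition is imposed, and the result applies, for instance, to all discrete harmonic functions.

For the same recurrences we show that a stationary random solution with countably many values is periodic. We also treat the remaining recurrences on $\ZZ^2$, and systems on $\ZZ^d$ whose characteristic variety is a curve.
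\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A sequence obeying a linear recurrence has little freedom in where it vanishes. In characteristic zero, the theorem of Skolem, Mahler, and Lech shows that its zeros form finitely many arithmetic progressions together with a finite set. B\'ezivin \cite{Bez} and Methfessel \cite{Me} obtained results of the same kind for recurrences with variable coefficients, with a set of density zero in place of the finite set.

For arrays indexed by $\ZZ^d$ much less is known. Laurent \cite{La} studied the zeros of exponential polynomials, which solve systems having a finite-dimensional space of solutions. In positive characteristic there are multivariate theorems of Adamczewski and Bell \cite{AB} and of Dong and Shafrir \cite{DS}. As explained in \cite{AB}, an exact description of multivariate zero sets in characteristic zero runs into hard Diophantine problems. It is therefore natural to ask for a description up to sets of small density.

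Let $f=\sum_m c_mu^m$ be a Laurent polynomial in $u_1$ and $u_2$, and consider the arrays $x\colon\ZZ^2\to\CC$ satisfying
\begin{equation}\label{eqn:recurrence}
\sum_m c_m\,x(n+m)=0\quad\text{for all $n\in\ZZ^2$}.
\end{equation}
Such an array depends on infinitely many free parameters and may grow arbitrarily fast. The closest earlier result on its zeros is due to Buhovsky, Logunov, Malinnikova, and Sodin \cite{BLMS}. They proved that a discrete harmonic function which is bounded, and in particular one which vanishes, on a set of density sufficiently close to $1$ is constant. We know of no earlier structure theorem for zero sets of arbitrary positive density, even for harmonic functions.

The purpose of this paper is to prove one. A \textit{line factor} of $f$ is a factor $u^e-\lambda$ with $e\in\ZZ^2$ primitive and $\lambda\ne0$. We show that $f$ has no line factor if and only if the following holds. For every $\veps>0$ there is a $q\ge1$ such that, for every $L$, every sufficiently large square $B$, and every solution $x$, all but at most $\veps|B|$ of the zeros $n\in B$ of $x$ satisfy
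\[
x(n+qm)=0\quad\text{for all $m\in\ZZ^2$ with $\|m\|_\infty\le L$}.
\]
The point is that $q$ depends on neither $L$ nor $x$. The proof gives no numerical bound for $q$.

In Section~\ref{sec:recurrences} we place all zero sets in one compact shift space and reduce to a nondegenerate case. Section~\ref{sec:edges} shows that, next to a large region where it vanishes, a nonzero solution satisfies few short linear relations. This builds on an observation in \cite{BLMS}, that a harmonic function vanishing on two diagonals is a polynomial, up to sign, on each later one. We pass from half-planes to bounded sets by enlarging a convex body, as in the coding arguments of Boyle and Lind \cite{BL} and their algebraic form in \cite{ELMW}. In Section~\ref{sec:stationary} we apply this to the difference of two samples of a stationary solution. Our main result, Theorem~\ref{thm:main}, is proved in Section~\ref{sec:characterization}. The examples in Section~\ref{sec:examples} show why it takes the form it does. Section~\ref{sec:lines} deals with recurrences that have line factors, and Section~\ref{sec:systems} with systems on $\ZZ^d$.

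\section{Recurrences and their zero sets}\label{sec:recurrences}

Let $R=\CC[u_1^{\pm1},u_2^{\pm1}]$ act on arrays by $(u^mx)(n)=x(n+m)$. Throughout, $f\in R$ is neither zero nor a unit. Let $X_f=\{x:fx=0\}$ be the space of solutions of \eqref{eqn:recurrence}, let $\V(f)\subset(\CC^\times)^2$ be the curve defined by $f$, and let $\Newt(f)$ be the convex hull of $\supp f$. Put $B_r=[-r,r]^2\cap\ZZ^2$. A set or an array is \textit{periodic} if it is invariant under a subgroup of finite index in $\ZZ^2$.

Line factors of $f$ correspond to components of $\V(f)$ that are cosets of one-dimensional subtori. If there are none, then $\Newt(f)$ is two-dimensional.

We identify an array $x$ with the linear functional $u^n\mapsto x(n)$ on $R$. For $Z\subset\ZZ^2$ put
\[
I(Z)=fR+\lin\{u^n:n\in Z\},\qquad W(Z)=\{x\in X_f:x|_Z=0\}.
\]
Then $W(Z)$ is the annihilator of $I(Z)$. Hence $u^n\in I(Z)$ if and only if every element of $W(Z)$ vanishes at $n$.

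\begin{definition}
A set $Z\subset\ZZ^2$ is \textit{$f$-closed} if $u^n\in I(Z)$ implies that $n\in Z$. The collection of $f$-closed sets is denoted by $\SZ_f$.
\end{definition}

The zero set of every solution is $f$-closed, and an $f$-closed set $Z$ is the set of common zeros of $W(Z)$. The space $\SZ_f$ is defined by conditions of the form ``if $F\subset Z$ then $n\in Z$'' with $F$ finite. It is therefore a compact shift-invariant subset of $\{0,1\}^{\ZZ^2}$.

\begin{remark}\label{rem:local}
Suppose that $x$ is given only on a square $B$ and satisfies those equations \eqref{eqn:recurrence} that involve only points of $B$. Since $\Newt(fg)=\Newt(f)+\Newt(g)$, the functional $x$ kills every multiple of $f$ supported in $B$. It therefore extends to an element of $X_f$.

Also, whether $u^n\in I(Z)$ is unaffected by extending the field of coefficients. Our results on zero sets thus hold over every field of characteristic zero, with line factors taken over its algebraic closure.
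\end{remark}

We will use coordinates adapted to an edge $E$ of a two-dimensional $\Newt(f)$. Choose a basis $e=e_E$, $e'$ of $\ZZ^2$ with $e$ parallel to $E$ and $e'$ pointing outward across $E$. Put $T=u^e$ and $S=u^{e'}$. After multiplying $f$ by a monomial, we have
\begin{equation}\label{eqn:edge}
f=\phi_0(T)+\phi_1(T)S^{-1}+\dots+\phi_K(T)S^{-K}.
\end{equation}
Here $K\ge1$, $\phi_K\ne0$, and the \textit{edge polynomial} $\phi_0$ is a nonconstant polynomial with $\phi_0(0)\ne0$. If $f$ has no line factor, then the $\phi_k$ have no common root in $\CC^\times$.

\begin{definition}\label{def:nondegenerate}
Say that $f$ is \textit{nondegenerate} if it has no line factor and
\begin{enumerate}
\item[(a)] no quotient of two distinct roots of an edge polynomial is a root of unity, and
\item[(b)] $f(u)$ and $f(\xi u)$ are coprime for every torsion point $\xi\ne1$ of $(\CC^\times)^2$.
\end{enumerate}
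\end{definition}

As in one dimension, degeneracy is removed by passing to a sublattice. Define $f\dec q\in R$ by
\[
f\dec q(u_1^q,u_2^q)=\prod_{\xi^q=1}f(\xi u).
\]
The right side is a multiple of $f$. So if $x\in X_f$ and $a\in\ZZ^2$, then $m\mapsto x(a+qm)$ lies in $X_{f\dec q}$. Similarly, if $Z$ is $f$-closed, then $\{m:a+qm\in Z\}$ is $f\dec q$-closed.

\begin{lemma}\label{lem:decimation}
If $f$ has no line factor, then no $f\dec q$ has one, and $f\dec q$ is nondegenerate for some $q$.
\end{lemma}

\begin{proof}
The components of $\V(f\dec q)$ are the images of those of $\V(f)$ under the $q$th power map, so none is a coset. The roots of the edge polynomials of $f\dec q$ are the $q$th powers of those of $f$. Hence (a) holds once $q$ is divisible by the orders of finitely many roots of unity.

Each component of $\V(f)$ has finite stabilizer, since it is not a coset. So only finitely many torsion points $\zeta$ satisfy $C=\zeta C'$ for some components $C$, $C'$ of $\V(f)$. Take $q$ divisible by their orders as well. If translation by a torsion point $\xi$ carries one component of $\V(f\dec q)$ onto another, then $\xi=\zeta^q$ for one of these $\zeta$. Thus $\xi=1$, which proves (b).
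\end{proof}

\section{Solutions vanishing along an edge}\label{sec:edges}

In this section $f$ is nondegenerate. Recall Szemer\'edi's theorem \cite{Sz}: given $k$ and $\delta>0$, there is an $H$ such that any $\delta H$ out of $H$ consecutive integers include an arithmetic progression with $k$ terms. We first use it to bound the number of zeros of an exponential polynomial linearly in its degree.

\begin{lemma}\label{lem:one-variable}
Let $\lambda_1,\dots,\lambda_s\in\CC^\times$, with no $\lambda_a/\lambda_b$ a root of unity for $a\ne b$, and let $\delta>0$. There is a $C$ with the following property. If $A_1,\dots,A_s$ are polynomials of degree less than $N$, not all zero, then $\sum_aA_a(i)\lambda_a^i$ has at most $\delta\ell$ zeros among any $\ell\ge CN$ consecutive integers.
\end{lemma}

\begin{proof}
Discarding terms, we may assume that every $A_a\ne0$. Choose $H$ for density $\delta/2$ and progressions with $s+1$ terms, and put $C=4sH^2/\delta$.

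Suppose that there are more than $\delta\ell$ zeros. Cut the interval into blocks of length $H$ and a shorter remainder. At least $\delta\ell/(4H)$ blocks contain $\delta H/2$ or more zeros. Hence there is an $h$ with $1\le h\le H$ such that $i,i+h,\dots,i+(s-1)h$ are all zeros for at least $\delta\ell/(4H^2)\ge sN$ values of $i$. Each such $i$ is a root of the polynomial
\[
\det\bigl[A_a(i+kh)\lambda_a^{kh}\bigr]_{0\le k<s,\;1\le a\le s},
\]
whose degree is less than $sN$. But its coefficient in degree $\sum_a\deg A_a$ is a nonzero multiple of the Vandermonde determinant of the distinct numbers $\lambda_a^h$. This is a contradiction.
\end{proof}

Now fix an edge $E$ and the notation \eqref{eqn:edge}. The \textit{rows} of an array $y$ are the sequences $y_j(i)=y(ie+je')$, on which $T$ acts as the shift. Thus $y\in X_f$ exactly when
\begin{equation}\label{eqn:rows}
\phi_0(T)y_j+\phi_1(T)y_{j-1}+\dots+\phi_K(T)y_{j-K}=0\quad\text{for all $j$}.
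\end{equation}

\begin{lemma}\label{lem:rows}
Let $Y\in X_f$ have $Y_j=0$ for $j<0$ and $Y_0\ne0$. Assume that each row is annihilated by some nonzero polynomial in $T$. If $0\ne D\in\CC[T]$ annihilates $Y_{J-K+1},\dots,Y_J$, then $J<K\deg D$.
\end{lemma}

\begin{proof}
We first prove the following statement.
\begin{enumerate}
\item[($*$)] If $y\in X_f$ has $y_j=0$ for $j<0$, and $Dy_j=0$ for all $j\le J$, then $y_j=0$ for all $j\le J-K\deg D$.
\end{enumerate}
Removing one factor of $D$ at a time, it is enough to treat $D=T-\lambda$ with $\lambda\ne0$. Then $y_j(i)=a_j\lambda^i$ for $j\le J$. Since $f$ has no line factor, there is a least $k$ with $\phi_k(\lambda)\ne0$. Suppose that $j$ is least with $a_j\ne0$ and that $j\le J-K$. Then \eqref{eqn:rows} in row $j+k$ gives $\phi_k(\lambda)a_j=0$, which is impossible. This proves $(*)$.

Define $y_j=DY_j$ for $j\le J$ and $y_j=0$ for $j>J$. The rows $y_{J-K+1},\dots,y_J$ vanish, so $y$ satisfies \eqref{eqn:rows}. Only finitely many rows of $y$ are nonzero, so a single nonzero polynomial annihilates all of them. Using $(*)$ for that polynomial with arbitrarily large $J$ gives $y=0$. Thus $DY_j=0$ for all $j\le J$. Since $Y_0\ne0$, applying $(*)$ to $Y$ shows that $J<K\deg D$.
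\end{proof}

\begin{lemma}\label{lem:few-rows}
Let $0\ne p\in\CC[T]$ and $\delta>0$. There is a $J_0$ such that, for every $Y$ as in Lemma~\ref{lem:rows} and every $J\ge J_0$, fewer than $\delta J$ of the rows $Y_0,\dots,Y_{J-1}$ are annihilated by $p$.
\end{lemma}

\begin{proof}
Regard $S^Kf$ as a polynomial in $S$ over $\CC(T)$, and let $h\ge1$. Its roots are nonzero. By Definition~\ref{def:nondegenerate}(b) and Gauss's lemma, distinct roots have distinct $h$th powers. Also, the derivative of $S^h$ is nonzero at each root. Hence $S^h$ generates the $K$-dimensional algebra $\CC(T)[S]/(S^Kf)$. Clearing denominators, we obtain $0\ne D_h\in\CC[T]$ such that
\[
D_hS^k\in fR+\sum_{b=0}^{K-1}\CC[T^{\pm1}]\,S^{bh}\quad\text{for $0\le k<K$}.
\]

Suppose that $p$ annihilates $Y_j,Y_{j+h},\dots,Y_{j+(K-1)h}$. Then $pD_h$ annihilates $Y_j,\dots,Y_{j+K-1}$, and so $j<K\deg(pD_h)$ by Lemma~\ref{lem:rows}.

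Choose $H$ for density $\delta/2$ and progressions with $K+1$ terms, and put $j_0=\max_{h\le H}K\deg(pD_h)$. Among any $H$ consecutive rows with indices at least $j_0$, fewer than $\delta H/2$ are annihilated by $p$. The number in question is therefore at most $j_0+\delta(J+H)/2$, which is less than $\delta J$ for large $J$.
\end{proof}

We need to count short linear relations as well as zeros. For a nonempty finite set $\SP$ of nonzero polynomials in one variable, put
\[
N_E(y,\SP)=\{n\in\ZZ^2:(p(u^{e_E})y)(n)=0\text{ for some $p\in\SP$}\}.
\]
When $\SP=\{1\}$ this is the zero set of $y$.

\begin{lemma}\label{lem:strip}
Given $\SP$ and $\delta>0$, there are $\kappa>0$ and $\ell_0$ with the following property. Let $\ell\ge\ell_0$ be an integer. Suppose that $y\in X_f$, that $y(0)\ne0$, and that $y_j(i)=0$ for $|i|\le\ell$ and $-K\le j<0$. Then $N_E(y,\SP)$ contains less than a proportion $\delta$ of the lattice points
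\[
\{ie+je':|i|\le\ell/2,\ 0\le j<\lfloor\kappa\ell\rfloor\}.
\]
\end{lemma}

\begin{proof}
Let $m=\deg\phi_0$, and choose $c$ so that every $\phi_k$ is supported in $[-c,c]$. Define $Y\in X_f$ as follows. Put $Y_j=0$ for $j<0$. For $j=0,1,\dots$ in turn, let $Y_j$ be the unique sequence satisfying \eqref{eqn:rows} that agrees with $y_j$ at $0,\dots,m-1$. Then $Y_0\ne0$, and induction on $j$ shows that
\[
\phi_0^{\,j+1}Y_j=0,\qquad Y_j(i)=y_j(i)\quad\text{for $|i|\le\ell-c(j+1)$}.
\]
Put $J=\lfloor\kappa\ell\rfloor$. If $\kappa<1/(4c)$ and $\ell$ is large, then $(py_j)(i)=(pY_j)(i)$ whenever $p\in\SP$, $0\le j<J$, and $|i|\le\ell/2$. So we may replace $y$ by $Y$.

Apply Lemma~\ref{lem:few-rows} to the product of the elements of $\SP$. For large $\ell$, fewer than $\delta J/2$ of the rows $Y_0,\dots,Y_{J-1}$ are annihilated by an element of $\SP$. For every other row and every $p\in\SP$, the sequence $pY_j$ is nonzero and is annihilated by $\phi_0^J$. It therefore has the form $\sum_aA_a(i)\lambda_a^i$, where the $\lambda_a$ are the distinct roots of $\phi_0$ and $\deg A_a<mJ\le m\kappa\ell$.

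By Definition~\ref{def:nondegenerate}(a), Lemma~\ref{lem:one-variable} applies to these sequences. If $\kappa$ is small enough in terms of $f$, $|\SP|$, and $\delta$, each of them vanishes on a proportion at most $\delta/(2|\SP|)$ of the integers $|i|\le\ell/2$. Adding the two contributions proves the lemma.
\end{proof}

The parallelogram in Lemma~\ref{lem:strip} has area proportional to $\ell^2$, and so it is visible to the ergodic theorem.

\begin{definition}
A set $N\subset\ZZ^2$ is \textit{$(\delta,\eta,t_0)$-thick} if $|N\cap\Pi|\ge\delta|\ZZ^2\cap\Pi|$ whenever $t\ge t_0$ and $\Pi\subset[-t,t]^2$ is a convex set containing at least $\eta t^2$ lattice points.
\end{definition}

\begin{proposition}\label{prop:continuation}
Given $\SP$ and $\delta>0$, there is an $\eta>0$, and for every $t_0$ there is an $r$, with the following property. If $y\in X_f$ vanishes on $B_r$ and $N_E(y,\SP)$ is $(\delta,\eta,t_0)$-thick for every edge $E$, then $y=0$.
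\end{proposition}

\begin{proof}
Let $\Delta$ be a real translate of $\Newt(f)$ with $0$ in its interior. Write
\[
\Delta=\{v:w_E\cdot v\le b_E\text{ for all edges $E$}\},
\]
where the $w_E$ are primitive integer normals. By choosing the translation outside countably many lines, we arrange that $b_E/b_{E'}$ is irrational for $E\ne E'$. Then for each $t>0$ at most one edge of $t\Delta$ contains a lattice point.

Suppose that $y\ne0$ vanishes on $B_r$, and let $t$ be least such that $t\Delta$ meets $\supp y$. Then $t$ is at least a fixed multiple of $r$, so we may take it to be large. There is an edge $E$ of $\Delta$ such that $y$ is not identically zero on $tE$ and vanishes on the rest of $t\Delta$.

Use the coordinates \eqref{eqn:edge} for $E$. Since $t\Delta=\Delta+(t-1)\Delta$, a translate of $\Newt(f)$ whose corresponding edge lies in $tE$ is contained in $t\Delta$. Hence the restriction of $y$ to $tE$ satisfies the recurrence $\phi_0$. In particular, it cannot vanish at $\deg\phi_0$ consecutive points. So $y(n)\ne0$ for some lattice point $n\in tE$ within bounded distance of the midpoint of $tE$.

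For a constant $c_1>0$ depending only on $f$ and $\Delta$, the array $u^ny$ now satisfies the hypotheses of Lemma~\ref{lem:strip} with $\ell=\lfloor c_1t\rfloor$. We obtain a parallelogram in which $N_E(y,\SP)$ has proportion less than $\delta$. It lies in $[-c_2t,c_2t]^2$ and contains at least $c_3t^2$ lattice points, where $c_2,c_3>0$ do not depend on $y$, $r$, or $t_0$. Put $\eta=c_3/c_2^2$. If $r$ is so large that also $c_2t\ge t_0$, this contradicts thickness.
\end{proof}

\section{Stationary spaces of solutions}\label{sec:stationary}

Let $\sigma$ be a measure-preserving $\ZZ^2$-action on a standard probability space $(\Omega,\mu)$.

\begin{lemma}\label{lem:thick}
Suppose that $\sigma$ is ergodic, that $\mu(G)>\delta$, and that $\eta>0$. For almost every $\omega$, the set $\{n:\sigma^n\omega\in G\}$ is $(\delta,\eta,t_0)$-thick for some $t_0$.
\end{lemma}

\begin{proof}
The pointwise ergodic theorem holds along the dilates of a rectangle with a corner at the origin \cite[Chapter~6]{Kr}. By inclusion and exclusion it holds, for almost every $\omega$, along the dilates of all axis-parallel squares with rational vertices.

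Divide $[-t,t]^2$ into $M^2$ equal squares. The boundary of a convex set meets $O(M)$ of them. Let $t\to\infty$ and then $M\to\infty$. The number of $n\in\Pi$ with $\sigma^n\omega\in G$ is then $\mu(G)|\ZZ^2\cap\Pi|+o(t^2)$, uniformly over convex $\Pi\subset[-t,t]^2$.
\end{proof}

\begin{definition}
A \textit{discrete stationary family} is a family of subspaces $W_\omega\subset X_f$ with $W_{\sigma^n\omega}=u^nW_\omega$, such that for every finite $A\subset\ZZ^2$ the restriction $W_\omega|_A\subset\CC^A$ is a measurable function of $\omega$ taking countably many values.
\end{definition}

The next result is the central step. At most sites, an element of a finite-dimensional family lies locally in one of finitely many spaces of small dimension. So does the difference of elements taken from two different samples. Proposition~\ref{prop:continuation} therefore applies to this difference, although the two samples need have no zeros in common.

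\begin{theorem}\label{thm:stationary}
Let $f$ be nondegenerate, and let $(W_\omega)$ be a discrete stationary family of finite-dimensional subspaces of $X_f$. Then almost every $W_\omega$ is invariant under a subgroup of finite index in $\ZZ^2$.
\end{theorem}

\begin{proof}
By ergodic decomposition we may assume that $\sigma$ is ergodic. Then $\dim W_\omega$ is almost everywhere a constant $\rho$. Let
\[
A=\bigcup_E\{0,e_E,2e_E,\dots,2\rho e_E\}.
\]
Choose a finite collection $\mathscr{U}$ of subspaces of $\CC^A$, each of dimension at most $\rho$, such that $G=\{\omega:W_\omega|_A\in\mathscr{U}\}$ has measure greater than $3/4$.

For $U,U'\in\mathscr{U}$ we have $\dim(U+U')\le2\rho$. So for each edge $E$ there is a nonzero polynomial $p=\sum_{k=0}^{2\rho}p_kT^k$ with
\[
\sum_kp_k\,z(ke_E)=0\quad\text{for all $z\in U+U'$}.
\]
Let $\SP$ consist of one such polynomial for each triple $(U,U',E)$. If $y\in W_\omega+W_{\omega'}$ and both $\sigma^n\omega$ and $\sigma^n\omega'$ lie in $G$, then $(u^ny)|_A$ lies in some $U+U'$. Hence, for every $E$,
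\begin{equation}\label{eqn:two-samples}
N_E(y,\SP)\supset\{n:\sigma^n\omega\in G\}\cap\{n:\sigma^n\omega'\in G\}.
\end{equation}

Take $\eta$ from Proposition~\ref{prop:continuation} for this $\SP$ and $\delta=1/2$. By Lemma~\ref{lem:thick} there are $t_0$ and a set $\Omega_0$ of positive measure on which $\{n:\sigma^n\omega\in G\}$ is $(3/4,\eta,t_0)$-thick. For $\omega,\omega'\in\Omega_0$, the right side of \eqref{eqn:two-samples} is $(1/2,\eta,t_0)$-thick. So there is a single $r$ such that restriction to $B_r$ is injective on $W_\omega+W_{\omega'}$ for all $\omega,\omega'\in\Omega_0$.

Since $W_\omega|_{B_r}$ takes countably many values, it is constant on some $\Omega_1\subset\Omega_0$ of positive measure. Let $\omega,\omega'\in\Omega_1$. Each element of $W_\omega$ agrees on $B_r$ with an element of $W_{\omega'}$, and so is equal to it. Thus $W_\omega$ is a fixed space $W$ on $\Omega_1$.

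The sets $\sigma^n\Omega_1$ all have the same positive measure, and two of them are disjoint when the corresponding spaces $u^nW$ differ. Hence $W$ has finitely many translates. By ergodicity, almost every $W_\omega$ is one of these.
\end{proof}

Before turning to zero sets we record a consequence for individual solutions.

\begin{proposition}\label{prop:countable}
Suppose that $f$ has no line factor. A stationary random solution $x\in X_f$ with values in a countable subset of $\CC$ is almost surely periodic.
\end{proposition}

\begin{proof}
Restricting $x$ to the cosets of $q\ZZ^2$, we may assume by Lemma~\ref{lem:decimation} that $f$ is nondegenerate. Apply Theorem~\ref{thm:stationary} to the spaces $\CC x$. Almost every nonzero $x$ is then an eigenvector of some positive power of each $u_i$. By Poincar\'e recurrence, a nonzero value of $x$ recurs under that power. So the eigenvalue is a root of unity.
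\end{proof}

\begin{remark}
For solutions with finitely many values, periodicity follows from the work of Kari and Szabados \cite{KS}, and no measure is needed. For stationary solutions with unrestricted values, see Bou-Rabee \cite{BR}, where the zeros of $f$ on the unit torus govern whether nonconstant ones exist. Proposition~\ref{prop:countable} allows $f$ to vanish along whole curves in the unit torus.
\end{remark}

\section{Characterization of recurrences with periodic zero sets}\label{sec:characterization}

We now apply Theorem~\ref{thm:stationary} to the spaces $W(Z)$. Working with these spaces, rather than with one solution, is what removes any need to control growth.

\begin{proposition}\label{prop:periodic}
If $f$ has no line factor, then every shift-invariant probability measure $\mu$ on $\SZ_f$ is carried by the periodic sets.
\end{proposition}

\begin{proof}
Choose $q$ so that $f\dec q$ is nondegenerate. Each set $\{m:a+qm\in Z\}$ is $f\dec q$-closed and has a shift-invariant distribution, and $Z$ is periodic if all of these are. So we may assume that $f$ is nondegenerate. We may also assume that $\mu$ is ergodic. If $\mu(0\in Z)=0$, then $Z$ is almost surely empty, so let $0<\delta<\mu(0\in Z)$.

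Take $\eta$ from Proposition~\ref{prop:continuation} for $\delta$ and $\SP=\{1\}$. By Lemma~\ref{lem:thick}, almost every $Z$ is $(\delta,\eta,t_0)$-thick for some $t_0$. For such $Z$, restriction to some $B_r$ is injective on $W(Z)$. Hence $W(Z)$ is almost surely finite-dimensional.

Clearly $W(Z-n)=u^nW(Z)$. For finite $A$, the space $W(Z)|_A$ is the annihilator in $\CC^A$ of $I(Z)\cap\lin\{u^n:n\in A\}$. This finite-dimensional intersection is unchanged when $Z$ is replaced by $Z\cap B_r$, provided $r$ is large enough in terms of $Z$. So $W(Z)|_A$ is measurable and takes countably many values.

By Theorem~\ref{thm:stationary}, almost every $W(Z)$ is invariant under a subgroup of finite index. So is its set of common zeros, which is $Z$.
\end{proof}

To obtain a spacing that works for all measures at once, we use a theorem of Beukers and Smyth \cite{BS}. If $g\in R$ has no line factor, then $\V(g)$ contains at most $22\operatorname{area}(\Newt(g))$ torsion points.

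\begin{lemma}\label{lem:box}
If $f$ has no line factor, then there is an $s$ such that the only periodic $f$-closed set containing $B_s$ is $\ZZ^2$.
\end{lemma}

\begin{proof}
Let $s$ be an integer with $s\ge22\operatorname{area}(\Newt(f))$. Suppose that $Z\ne\ZZ^2$ is $f$-closed and invariant under $Q\ZZ^2$. Then $R/I(Z)$ is a nonzero finitely generated module over $\CC[u_1^{\pm Q},u_2^{\pm Q}]$, so it has a one-dimensional quotient module. This gives $0\ne y\in W(Z)$ and $z\in(\CC^\times)^2$ with $y(n+Qm)=z^{Qm}y(n)$ for all $n$ and $m$. Hence
\[
y(n)=\sum_{\xi^Q=1}a_\xi(z\xi)^n.
\]
Since $fy=0$, we have $f(z\xi)=0$ whenever $a_\xi\ne0$. Applying the theorem of Beukers and Smyth to $f(zu)$ shows that at most $s$ of the $a_\xi$ are nonzero.

A product of at most $s-1$ operators of the form $u_i-\lambda$ therefore takes $y$ to a single nonzero exponential, which does not vanish at $0$. So $y$ cannot vanish on $B_s$, and $B_s\not\subset Z$.
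\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $f\in R$ be neither zero nor a unit. The following are equivalent.
\begin{enumerate}
\item[(1)] $f$ has no line factor.
\item[(2)] Every shift-invariant probability measure on $\SZ_f$ is carried by the periodic sets.
\item[(3)] For every $\veps>0$ there is a $q\ge1$ with the following property. For every $L$ there is an $N_0$ such that, for every $x\in X_f$ and every square $B$ of side at least $N_0$,
\[
\bigl|\{n\in B:x(n)=0\text{ and }x(n+qm)\ne0\text{ for some }m\in B_L\}\bigr|\le\veps|B|.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:periodic} shows that $(1)\Rightarrow(2)$.

$(1)\Rightarrow(3)$: By Proposition~\ref{prop:periodic}, and Lemma~\ref{lem:box} applied to each $f\dec k$, there are integers $s_k$ such that the following hold almost surely for every invariant probability measure on $\SZ_f$.
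\begin{enumerate}
\item[(i)] If $0\in Z$, then $k\ZZ^2\subset Z$ for some $k\ge1$.
\item[(ii)] If $kB_{s_k}\subset Z$, then $k\ZZ^2\subset Z$.
\end{enumerate}
Consider the increasing sequence of clopen sets
\[
U_j=\{Z\in\SZ_f:0\notin Z,\text{ or }kB_{s_k}\subset Z\text{ for some }k\le j\}.
\]
The functions $\mu\mapsto\mu(U_j)$ are continuous on the compact set of invariant probability measures, and by (i) they increase to $1$. By Dini's theorem there is a $j$ with $\mu(U_j)>1-\veps$ for all invariant $\mu$. Put $q=j!$. By (ii), for each $L$ the clopen set
\[
F_L=\{Z\in\SZ_f:0\in Z,\ qB_L\not\subset Z\}
\]
has $\mu(F_L)<\veps$ for all invariant $\mu$.

Suppose that no $N_0$ exists for this $L$. Then there are zero sets $Z$ and arbitrarily large squares $B$ for which $|B|^{-1}\sum_{n\in B}\delta_{Z-n}$ gives $F_L$ mass greater than $\veps$. A weak limit of these measures is invariant and gives $F_L$ mass at least $\veps$, a contradiction.

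Finally, suppose that $u^e-\lambda$ divides $f$, and complete $e$ to a basis $e$, $e'$. For every sequence $(a_j)$, the array $x(ie+je')=\lambda^ia_j$ lies in $X_f$. Let the $a_j$ be independent and uniform in $\{0,1\}$. The zero set of $x$ is then stationary and almost surely not periodic, so (2) fails. Almost surely, for every $q$, the zeros $n$ with $x(n+qe')\ne0$ have density $1/4$. So (3) fails as well.
\end{proof}

\begin{remark}
Suppose that $f$ has no line factor and that $x\in X_f$ vanishes on a set of upper Banach density greater than $\veps$. Then $x$ vanishes on arbitrarily large square grids of one spacing $q=q(f,\veps)$. The multidimensional Szemer\'edi theorem also provides large grids of zeros, but their spacing must in general grow with their size.
\end{remark}

\section{Examples}\label{sec:examples}

In these examples we write $u$, $v$ for the variables and $(i,j)$ for a point of $\ZZ^2$. A polynomial whose Newton polygon is a triangle has no line factor, since a triangle has no pair of parallel edges.

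\begin{example}
(\textit{Difference tables}.) Let $f=v-u+1$. For any sequence $a$, the table $x(i,j)=(\Delta^ja)(i)$ of iterated differences satisfies this recurrence. By Remark~\ref{rem:local}, the conclusion of Theorem~\ref{thm:main}(3) holds for every large square in such a table. The spacing $q$ is the same for all sequences $a$.
\end{example}

\begin{example}
(\textit{Pascal's triangle}.) Let $f=1+u-uv$. Put $x(i,j)=\binom ji$ for $i\ge0$ and $x(i,j)=0$ for $i<0$. The zero set is $\{i<0\}\cup\{0\le j<i\}$. It has positive density but contains no coset of a subgroup of finite index. Thus $B_L$ cannot be replaced by $\ZZ^2$ in Theorem~\ref{thm:main}(3).
\end{example}

\begin{example}
(\textit{Harmonic functions}.) Let $f=u+u^{-1}+v+v^{-1}-\theta$ with $\theta\ne0$. For each edge, the middle coefficient $\phi_1$ in \eqref{eqn:edge} is a monomial, so $f$ has no line factor. Hence Theorem~\ref{thm:main} applies to the corresponding eigenfunctions of the discrete Laplacian, and for $\theta=4$ to all harmonic functions.

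As in an example of Chelkak recorded in \cite{BLMS}, the function $\sin(\pi i/Q)e^{bj}$ is harmonic when $\cosh b=2-\cos(\pi/Q)$. Its zero set is $Q\ZZ\times\ZZ$, so $q$ must depend on $\veps$. The harmonic function $ij$ shows that some zeros must be excepted.
\end{example}

\begin{example}
(\textit{Level sets}.) If $x\in X_f$ and $c\in\CC$, then $x-c$ is annihilated by $(2-u-v)f$. So when $f$ has no line factor, Theorem~\ref{thm:main}(3) holds for all level sets. For instance, an integer-valued harmonic function that is bounded on a set of positive density is constant on arbitrarily large grids of a fixed spacing.
\end{example}

\begin{example}
(\textit{Positive characteristic}.) Let $f=1+u+v$ over $\mathbb{F}_2$, and let $x$ be a Haar-random solution, as in Ledrappier's example \cite{Led}. This random array is ergodic, and $x(n)$ and $x(n+m)$ are independent and uniform for every $m\ne0$. Hence Theorem~\ref{thm:main}(3) fails for $\veps<1/4$, and Proposition~\ref{prop:countable} fails too.
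\end{example}

\section{Recurrences with line factors}\label{sec:lines}

Call a product of finitely many polynomials $u^e-\lambda$, with $e\ne0$ and $\lambda\ne0$, a \textit{line product}. Line products annihilate arrays such as $a(i)+b(j)+c(i+j)$, which are assembled from arbitrary sequences. We show that, for any recurrence, arrays annihilated by line products account locally for all zeros of positive density.

We use the theorem of Furstenberg and Katznelson \cite{FK}. Given a finite $A\subset\ZZ^2$ and $\delta>0$, there is an $H$ such that every subset of proportion $\delta$ in a square of side $H$ contains a set $n+hA$ with $1\le h\le H$.

\begin{theorem}\label{thm:lines}
For every $f$ there is a $q_0\ge1$ with the following property. For every $\veps>0$ there is a line product $G$ such that, for every $L$, all sufficiently large squares $B$, and all $x\in X_f$, all but at most $\veps|B|$ of the zeros $n\in B$ of $x$ satisfy
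\[
\bigl(G(u_1^{q_0},u_2^{q_0})x\bigr)(n+q_0m)=0\quad\text{for all $m\in B_L$}.
\]
\end{theorem}

\begin{proof}
Write $f=f_0g$, where $f_0$ has no line factor and $g$ is a line product. If $f_0$ is a unit, take $q_0=1$ and $G=g$. Otherwise choose $q_0$ so that $f_0\dec{q_0}$ is nondegenerate. Since $g\dec{q_0}$ is a unit times a line product, we may work on each coset of $q_0\ZZ^2$ separately. So assume that $q_0=1$ and that $f_0$ is nondegenerate.

Let $g=\prod_a(u^{e_a}-\lambda_a)$, and put $g_h=\prod_a(u^{he_a}-\lambda_a^h)$. Then $g$ divides $g_h$, so $g_hx\in X_{f_0}$. Also $\supp g_h\subset hA$, where $A$ is the set of subset sums of the $e_a$, and $0\in A$.

Choose $H$ for $A$ and $\delta=\veps/4$. Consider the zeros $n$ of $x$ for which $x$ vanishes on none of the sets $n+hA$ with $h\le H$. They contain no such set, so a large square $B$ has at most $\veps|B|/2$ of them. Every other zero of $x$ is a zero of $g_hx$ for some $h\le H$.

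Take $q$ from Theorem~\ref{thm:main}(3) for $f_0$ and $\veps/(2H)$. Given $L'$, and for large $B$, all but $\veps|B|$ of the zeros $n\in B$ then have the following property. For some $h\le H$, the solution $y=u^ng_hx\in X_{f_0}$ vanishes on $qB_{L'}$.

For such $y$, the array $m\mapsto\sum_{\xi^q=1}\xi^my(m)$ vanishes on $B_{L'}$. Its summand indexed by $\xi$ is annihilated by $f_0(\xi^{-1}u)$. Put
\[
F=\prod_{\xi^q=1,\ \xi\ne1}f_0(\xi^{-1}u).
\]
Then $Fy=0$ on $B_{L'-c}$, where $c$ depends only on $F$. By nondegeneracy $F$ and $f_0$ are coprime, so the ideal they generate contains a nonzero polynomial $D(u_1)$. We may take $D$ monic with $D(0)\ne0$. If $L'$ is large enough in terms of $L$, then $Dy=0$ on $B_L$. Hence $G=D\prod_{h\le H}g_h$ has the required property.
\end{proof}

\section{Systems in higher dimensions}\label{sec:systems}

Let $d\ge2$ and $R_d=\CC[u_1^{\pm1},\dots,u_d^{\pm1}]$. For an ideal $\fa\subset R_d$, define solutions, the variety $\V(\fa)\subset(\CC^\times)^d$, and $\fa$-closed subsets of $\ZZ^d$ as before, with $\fa$ in place of $fR$. Here $B_r$ denotes a cube.

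\begin{theorem}\label{thm:systems}
Suppose that $\V(\fa)$ has dimension at most one and contains no coset of a one-dimensional subtorus. Then the conclusion of Theorem~\ref{thm:main}\textup{(3)} holds for the solutions of $\fa$, with cubes in place of squares.
\end{theorem}

\begin{proof}
It is enough to prove statements (i) and (ii) from the proof of Theorem~\ref{thm:main} with $\ZZ^d$ in place of $\ZZ^2$. The rest of that proof is unchanged.

For each irreducible curve $C\subset\V(\fa)$, the group
\[
\Lambda_C=\{n\in\ZZ^d:u^n\text{ is constant on }C\}
\]
has rank at most $d-2$. Call a rank two subgroup $\Lambda\subset\ZZ^d$ \textit{admissible} if $\Lambda\cap\Lambda_C=0$ for every $C$. In the torus with coordinate ring $\CC[\Lambda]$, the image of each $C$ is then a curve whose closure is not a coset. The image of each isolated point of $\V(\fa)$ also lies on such a curve. By the Nullstellensatz, $\fa\cap\CC[\Lambda]$ contains a nonzero nonunit $f_\Lambda$ without line factors.

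The slices $Z\cap(n+\Lambda)$ of an $\fa$-closed set are translates of $f_\Lambda$-closed sets. Fix an invariant probability measure on the $\fa$-closed sets. By Proposition~\ref{prop:periodic}, almost surely all slices along all admissible subgroups are periodic.

To prove (ii), choose admissible $\Lambda_1,\dots,\Lambda_t$ that generate $\ZZ^d$. This is possible because every vector outside finitely many proper subspaces lies in an admissible subgroup. Each $k\Lambda_i$ is admissible, so Lemma~\ref{lem:box} applies to its slices. Hence there is a constant $c=c(k)$ such that, almost surely, for every subgroup $\Gamma$ and every $r\ge c$,
\[
k(B_r+\Gamma)\subset Z\quad\text{implies that}\quad k(B_{r-c}+\Gamma+\Lambda_i)\subset Z.
\]
Using this $t$ times gives (ii) with $s_k=tc$.

To prove (i), consider the smooth projective models of the curves $C$. They have finitely many points at which some $u^n$ has a zero or pole, and the order of $u^n$ at such a point is a nonzero linear form in $n$. Choose an admissible $\Lambda$ on which none of these forms vanishes identically. Then each $C$ maps finitely to the torus of $\Lambda$. So $M=R_d/\fa$ is a finitely generated module over $\CC[\Lambda]$, and hence over each $\CC[k\Lambda]$.

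Let $M_k(Z)$ be the span in $M$ of those $u^n$ with $n+k\Lambda\subset Z$. It is a $\CC[k\Lambda]$-submodule, so it is generated by finitely many monomials. Thus it takes countably many values. Since $M_k(Z-n)=u^{-n}M_k(Z)$, every value of positive probability has finitely many translates.

If $0\in Z$, then almost surely $k\Lambda\subset Z$ for some $k$, and so $1\in M_k(Z)$. It follows that $u^n\in M_k(Z)$ for all $n$ in a subgroup of finite index. Since $Z$ is $\fa$-closed, it contains this subgroup, which proves (i).
\end{proof}

\begin{remark}
We do not know whether the same conclusion holds for varieties of higher dimension containing no coset of a nontrivial subtorus. Our proof uses the fact that each edge polynomial has finitely many roots.
\end{remark}

\end{document}
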